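\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{remark}{Remark}

\newcommand{\NP}{\ensuremath{\mathcal{NP}}}
\newcommand{\BPP}{\ensuremath{\mathcal{BPP}}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{0,1\}}
\newcommand{\unsat}{\mathrm{unsat}}
\newcommand{\GapUnsat}{\textrm{Gap-Unsat}}

\begin{document}

\title{On Random Negations and $\NP$-Hardness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In Feige's smoothed model an adversary writes a formula, and then each occurrence of a literal is negated independently with probability $p$. For $p=1/2$ this is the semirandom model, in which all signs are uniformly random. We show that formulas in these models are hard unless $\NP\subseteq\BPP$.

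For $p=1/2$ we prove that Max-3SAT has no polynomial-time approximation scheme, and that the least number of violated clauses cannot be approximated within any constant factor. The same holds for every nonconstant Boolean predicate that implies no clause of width two.

For every constant $p<1/2$ we prove that it is hard to distinguish satisfiable 3-CNF formulas from formulas in which every assignment violates a constant fraction of the clauses. Deciding satisfiability of $n$-variable formulas remains hard up to $p=\frac12-n^{-1/3+\eps}$.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A CNF formula consists of a hypergraph, which says which variables occur together in a clause, and a sign for each occurrence. The standard reductions to 3-SAT depend on every one of these signs. It is natural to ask how much of the hardness of the problem is left when the signs are unreliable.

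Feige~\cite{Feige07} introduced a model for this situation. Given an arbitrary formula $\Phi$, let $\Phi_p$ be obtained by reversing each sign independently with probability $p$. We call $\Phi_p$ a \emph{smoothed} formula. When $p=1/2$ the original signs are erased, the adversary controls only the hypergraph, and the formula is called \emph{semirandom}. An algorithm for these models has to succeed for every $\Phi$, but only with good probability over the noise.

The noise is known to help on dense instances. Smoothed $k$-CNF formulas with $\widetilde\Omega(n^{k/2})$ clauses can be refuted in polynomial time, just like fully random ones~\cite{GKM22}. For sparse instances, the evidence of hardness that we know of is inherited from fully random formulas, and consists of average-case conjectures and lower bounds for restricted algorithms. We ask whether smoothed and semirandom formulas are hard under the worst-case assumption $\NP\not\subseteq\BPP$, and we show that they are.

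\paragraph{A first example.}
It may seem that no reduction can survive uniformly random signs. All assignments have the same expected value, so a witness cannot be mapped to a good assignment that is fixed in advance. However, a witness can be mapped to a way of \emph{responding} to the signs.

Let $G$ be a cubic graph on $n$ vertices. Give each edge a block of $b$ Boolean variables. For each vertex write one constraint, the conjunction of the $3b$ variables on its edges, and choose all signs at random. The conjunctions of an independent set have disjoint variables, so they can be satisfied together whatever the signs are. The conjunctions of two adjacent vertices can be satisfied together only if they received the same signs on their common block, which has probability $2^{-b}$. Hence the expected optimum lies between the independence number $\alpha(G)$ and $\alpha(G)+\frac32 n2^{-b}$. Since $\alpha(G)$ is hard to approximate, so is the optimum, once $b$ is a large constant.

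This argument uses a constraint that is rarely satisfied, and yet costs only one unit to abandon. A clause is satisfied by most assignments, and a large collection of clauses with random signs has a cost that fluctuates from one assignment to another. Our main task is to recover the behavior of a long conjunction from short constraints over whose signs we have no control.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Motivation}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Smoothed analysis~\cite{ST04} explains the success of an algorithm by showing that its bad inputs are destroyed by a small perturbation. One could hope for such an explanation of the success of SAT solvers. Our results rule out an explanation based on perturbing the signs, even when the perturbation is nearly total.

A second motivation is the hardness of random 3-SAT~\cite{Feige02}, which is not known to follow from $\NP\not\subseteq\BPP$. A random formula has two independent sources of randomness, the hypergraph and the signs. For the optimization problem, we show that the second source is compatible with $\NP$-hardness.

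%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Our results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The statements below assume $\NP\not\subseteq\BPP$. They hold even if the algorithm is shown the formula $\Phi$ together with its perturbation $\Phi_p$.

\begin{itemize}
\item
For uniformly random signs, the least number of violated constraints cannot be approximated within any constant factor. Also, the largest number of satisfied constraints cannot be approximated within $1-\gamma$, for some constant $\gamma>0$ (Theorem~\ref{thm:uniform}). This holds for $k$-SAT, $k$-XOR and Not-All-Equal $k$-SAT for all $k\ge3$. More generally, it holds for every nonconstant predicate that can still be satisfied after any two of its inputs are fixed.

\item
For every $k\ge3$ and every constant $p<1/2$ there is $\gamma>0$ such that satisfiable smoothed $k$-CNF formulas cannot be distinguished from those in which every assignment violates a $\gamma$ fraction of the clauses (Theorem~\ref{thm:gap}). Thus the PCP theorem keeps its perfect completeness when, say, $49\%$ of the literals are negated at random.

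\item
For every $k\ge3$ and $\eps>0$, deciding the satisfiability of smoothed $k$-CNF formulas on $n$ variables is hard as long as $p\le\frac12-n^{-1/3+\eps}$ (Theorem~\ref{thm:bias}).
\end{itemize}

We do not settle the complexity of exact satisfiability at $p=1/2$, and we make no claim about refutation. The constants $\gamma$ given by our proofs are very small.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Our techniques}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We state our results using robust reductions, which Reichman and Shinkar~\cite{RS15} defined in order to study random deletions. In our variant the reduction may be randomized, and only the perturbed instance is required to have the right answer.

\begin{definition}
Let $A$ be a promise problem, and let $B$ be a promise problem about formulas. A \emph{$p$-robust reduction} from $A$ to $B$ is a polynomial-time algorithm that maps an instance $I$ of $A$ to a formula $\Phi$ with the following property. If $I$ is a YES-instance (a NO-instance), then $\Phi_p$ is a YES-instance (a NO-instance) of $B$ with probability $1-o(1)$. The probability is over the coins of the reduction and the noise.
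\end{definition}

If an instance of $B$ also contains a numerical threshold, the reduction supplies it and the noise does not change it.

\begin{proposition}\label{prop:bpp}
Suppose that some $\NP$-hard problem has a $p$-robust reduction to $B$. Suppose also that there is a randomized polynomial-time algorithm that, for every $\Phi$, when given $(\Phi,\Phi_p)$, errs on $\Phi_p$ with probability at most $1/3$. Then $\NP\subseteq\BPP$.
\end{proposition}

Indeed, one runs the reduction, samples the noise and calls the algorithm. The total error is at most $1/3+o(1)$.

For uniformly random signs, we imitate the conjunction of the first example using the fact that costs are integers. We construct a formula on visible variables $x$ and hidden variables $w$, in which the numbers of constraints violated at the different points $(x,w)$ are nearly independent Poisson variables with a large mean $\mu$. Such a variable is $\mu$ times more likely to equal $1$ than to equal $0$. So if the number of values of $w$ is chosen correctly, the minimum over $w$ is $0$ for a few random values of $x$ and is \emph{exactly} $1$ for all other values. The fluctuations disappear, and we can encode Vertex Cover in hypergraphs.

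For $p<1/2$ we must also keep the formula satisfiable, although any assignment fixed in advance violates a constant fraction of the perturbed clauses. Here we use the phase transition of random 2-SAT as an amplifier. An assignment to the original variables leaves behind a random 2-CNF formula on auxiliary variables. Its density depends slightly on the assignment, and we arrange that it lies below the critical density for good assignments and above it for bad ones.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Related Works}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Feige~\cite{Feige07} gave a refutation algorithm for dense smoothed 3-CNF formulas. Abascal, Guruswami and Kothari~\cite{AGK21} obtained strong refutation for all semirandom Boolean constraint satisfaction problems, and Guruswami, Kothari and Manohar~\cite{GKM22} did so for smoothed ones. Sum-of-squares lower bounds for random formulas, such as those of~\cite{KMOW17}, indicate that these algorithms need about the right number of constraints. The complementary setting, where the signs are worst-case and the hypergraph is fixed or random, is studied in~\cite{FJ12,AMX26}.

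Hardness under a constant amount of noise is known for several other problems. Gamarnik, Goldberg and Weber~\cite{GGW10} proved it for independent sets with random weights, and Boodaghians, Brakensiek, Hopkins and Rubinstein~\cite{BBHR20} proved it for Nash equilibria of perturbed games. Reichman and Shinkar~\cite{RS15} proved it for formulas whose clauses or variables are deleted at random. Deletions preserve every satisfying assignment, whereas random negations typically preserve none.

The closest earlier result to Theorem~\ref{thm:uniform} that we know of is due to Guruswami, Micciancio and Regev~\cite{GMR05}. They showed, by a reduction from Set Cover, that the covering radius of a linear code is $\NP$-hard to approximate within any constant. This concerns linear equations with the \emph{worst} right-hand side, and our treatment of parity constraints is similar in spirit. For the other predicates there is no linear structure to use. The fact that an extreme of independent Poisson variables can concentrate on two consecutive integers is classical; see Anderson~\cite{Anderson70} for maxima.

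%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $P:\bits^k\to\bits$ be a predicate. A \emph{$P$-formula} is a list of constraints $P(x_{i_1}\oplus \sigma_1,\dots,x_{i_k}\oplus \sigma_k)$, each on $k$ distinct variables. The bits $\sigma_j$ are the \emph{signs}, and $\Phi_p$ is obtained by flipping each sign of each constraint independently with probability $p$. We write $\unsat(\Phi)$ for the least number of constraints of $\Phi$ that an assignment can violate. A $k$-CNF formula is a $P$-formula where $P$ is the disjunction of $k$ bits.

We reduce from the following problems. For a hypergraph $H$, let $\tau(H)$ be the least size of a set of vertices that meets every edge.

\begin{theorem}[\cite{DGKR05}; see~\cite{GL17} for the degree bound]\label{thm:hvc}
For every $h\ge6$ there is $\Delta$ such that, given an $h$-uniform hypergraph $H$ with $n$ vertices and maximum degree at most $\Delta$, it is $\NP$-hard to distinguish $\tau(H)\le \frac{2n}{h-1}$ from $\tau(H)\ge \frac n2$.
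\end{theorem}

\begin{theorem}[\cite{ALMSS98,Hastad01}]\label{thm:cut}
There are constants $0<s_0<c_0<1$ such that it is $\NP$-hard to distinguish graphs that have a cut with at least a $c_0$ fraction of the edges from graphs in which every cut has at most an $s_0$ fraction.
\end{theorem}

There are $2N(N-1)$ clauses of width two on $N$ variables, and we call them \emph{2-clauses}. We need the scaling window of random 2-SAT, due to Bollob\'as, Borgs, Chayes, Kim and Wilson.

\begin{theorem}[\cite{BBCKW01}]\label{thm:window}
There are constants $\eps_0,\lambda_0>0$ with the following property. Consider a uniformly random set of $(1+\eps)N$ distinct 2-clauses on $N$ variables, where $\lambda_0N^{-1/3}\le|\eps|\le\eps_0$. It is satisfiable with probability $1-\Theta(1/(|\eps|^3N))$ if $\eps<0$, and with probability $\exp(-\Theta(\eps^3N))$ if $\eps>0$.
\end{theorem}

\begin{corollary}\label{cor:2sat}
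There are constants $a,A>0$ such that the following holds for all $\beta\in(0,1]$. Let $F$ consist of $m$ independent uniformly random 2-clauses on $N$ variables.
\begin{enumerate}
\item If $m\le(1-\beta)N$, then $F$ is unsatisfiable with probability at most $A/(\beta^3N)$.
\item If $m\ge(1+\beta)N$, then $F$ is satisfiable with probability at most $A\exp(-a\beta^3N)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By taking $A$ large we may assume that $\beta^3N$ exceeds a large constant. Given the number $m'$ of distinct clauses in $F$, they form a uniformly random set, and the probability that this set is satisfiable is nonincreasing in $m'$. Put $\beta'=\min(\beta,\eps_0)/2$. The first item follows by applying Theorem~\ref{thm:window} with $\lceil(1-\beta')N\rceil\ge m'$ clauses.

For the second item, keep only the first $\lceil(1+\beta)N\rceil\le2N$ clauses. Given its predecessors, each of them is a repetition with probability at most $1/(N-1)$. Hence there are at least $j=\lceil\beta N/2\rceil$ repetitions with probability at most $\binom{2N}{j}(N-1)^{-j}\le4^j/j!=O(e^{-j})$. Otherwise $m'\ge(1+\beta/2)N$, and we apply Theorem~\ref{thm:window} with $\lfloor(1+\beta')N\rfloor$ clauses.
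\end{proof}

We also use the bounded differences inequality~\cite{McD89}. If $Y$ is a function of $m$ independent random variables, and changing one of them changes $Y$ by at most $1$, then $\Pr[|Y-\E Y|\ge d]\le2\exp(-2d^2/m)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Constraint Satisfaction and Uniformly Random Signs}\label{sec:uniform}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Throughout this section $p=1/2$, so all signs are independent and uniform. Call a predicate of arity $k\ge3$ \emph{2-extendable} if every assignment to any two of its coordinates extends to a satisfying assignment. For $C>1$, the input to the problem $\GapUnsat_P(C)$ is a $P$-formula $\Psi$ and a number $T$. It is a YES-instance if $\unsat(\Psi)\le T$, and a NO-instance if $\unsat(\Psi)>CT$.

\begin{theorem}\label{thm:uniform}
Let $P$ be a nonconstant 2-extendable predicate, and let $C>1$. Then $\GapUnsat_P(C)$ is $\NP$-hard under a deterministic $1/2$-robust reduction. In the formulas it produces, every variable occurs a bounded number of times, and no two constraints have the same set of variables.

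In particular, unless $\NP\subseteq\BPP$, no polynomial-time algorithm approximates $\unsat(\Phi_{1/2})$ within a constant factor with probability $2/3$ for every $\Phi$. Moreover, there is $\gamma=\gamma(P)>0$ such that none approximates the largest number of satisfiable constraints of $\Phi_{1/2}$ within $1-\gamma$.
\end{theorem}

The reduction is assembled from gadgets of constant size. Consider a $P$-formula with $hb$ distinguished variables, its \emph{terminals}, which are divided into $h$ \emph{blocks} of $b$ variables. For an assignment $x\in(\bits^b)^h$ to the terminals, let $c(x)$ be the least number of constraints violated by an extension of $x$. This is a random variable, since the signs are random. We call $x$ \emph{lucky} if $c(x)=0$. A \emph{line} is a set of $2^b$ assignments obtained by fixing all blocks but one. The \emph{excess} of the formula is $\max_x\max(c(x)-1,0)$.

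\begin{definition}
Such a formula is an \emph{$(h,b)$-gadget with error $\eta$ and weight $\lambda$} if
\begin{description}
\item[(G1)] its expected excess is at most $\eta$;
\item[(G2)] each fixed line contains a lucky point with probability at least $1-\eta$;
\item[(G3)] each fixed point is lucky with probability at most $\lambda2^{-b}$.
\end{description}
\end{definition}

\begin{lemma}\label{lem:gadget}
Let $P$ be nonconstant and 2-extendable. For every $\eta\in(0,1/2)$ there is $\lambda=\lambda(P,\eta)$ such that, for all $h,b\ge1$, there is an $(h,b)$-gadget with error $\eta$ and weight $\lambda$. Its constraints have distinct sets of variables, and each of them contains a variable that is not a terminal.
\end{lemma}

It is important that $\lambda$ does not depend on $b$. We first deduce the theorem, and then construct the gadgets.

\begin{lemma}\label{lem:cover}
Fix $P$ as above, integers $h,\Delta$, and $\eps\in(0,1)$. There is a deterministic polynomial-time algorithm that maps an $h$-uniform hypergraph $H$, with $n$ vertices and maximum degree at most $\Delta$, to a $P$-formula $\Phi$ with $O(n)$ constraints such that
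\[
\Pr\big[\,|\unsat(\Phi_{1/2})-\tau(H)|\le\eps n\,\big]\ge1-2e^{-\Omega(n)}.
\]
\end{lemma}

\begin{proof}
Let $\eta=\frac{\eps}{4(\Delta+1)}$ and $\lambda=\lambda(P,\eta)$, and choose $b$ so that $\lambda^{h+1}2^{-b}\le\eta$.

Give each vertex $v$ its own $\Delta b$ variables, and place a $(1,\Delta b)$-gadget on them. Among these variables choose disjoint sets $X_{v,e}$ of size $b$, one for each edge $e$ that contains $v$. For each edge $e$, place an $(h,b)$-gadget whose blocks are the sets $X_{v,e}$ for $v\in e$. All gadgets have error $\eta$ and weight $\lambda$, and each has its own nonterminal variables. Let $\Phi$ be their union. There are at most $(\Delta+1)n$ gadgets, and each is a copy of one of two fixed formulas. Different gadgets have independent signs.

We first bound the optimum from above. Fix a vertex cover $S$ of size $\tau(H)$, and for each edge $e$ fix a vertex $v(e)\in S\cap e$. For each $v\notin S$, set its variables to the lexicographically first lucky point of its gadget. If there is none, set them to zero and say that the gadget \emph{fails}. Set the variables of the vertices in $S$ to zero, except for the blocks $X_{v(e),e}$. Now exactly one block of each edge gadget is unset. This defines a line, which depends only on the signs in the vertex gadgets. Set the last block so as to obtain a lucky point of the edge gadget. If this is impossible, set it arbitrarily and say that the edge gadget fails.

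By (G2), each gadget fails with probability at most $\eta$. A gadget that does not fail and does not belong to a vertex of $S$ has cost $0$. Every other gadget has cost at most $1$ plus its excess. By (G1),
\[
\E[\unsat(\Phi_{1/2})]\le\tau(H)+2\eta(\Delta+1)n=\tau(H)+\eps n/2 .
\]

For the lower bound, call an edge $e$ \emph{accidental} if some assignment satisfies all constraints of the gadget of $e$ and of the gadgets of its $h$ vertices. By (G3), a vertex gadget has at most $\lambda$ lucky points in expectation. So the expected number of ways to choose a lucky point for every $v\in e$ is at most $\lambda^h$. Each such choice determines a point of the edge gadget, which is lucky with probability at most $\lambda2^{-b}$. Therefore $e$ is accidental with probability at most $\lambda^{h+1}2^{-b}\le\eta$.

Given an optimal assignment, take every vertex whose gadget contains a violated constraint. Add one vertex from each edge that is accidental or whose gadget contains a violated constraint. By the definition of an accidental edge, this set is a vertex cover. Hence $\tau(H)$ is at most $\unsat(\Phi_{1/2})$ plus the number of accidental edges, and
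\[
\E[\unsat(\Phi_{1/2})]\ge\tau(H)-\eta\Delta n\ge\tau(H)-\eps n/2 .
\]
Finally, changing the signs of one constraint changes $\unsat(\Phi_{1/2})$ by at most $1$. There are $O(n)$ constraints, so the bounded differences inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Choose $h$ with $h-1>12C$, and take $\Delta$ from Theorem~\ref{thm:hvc}. Apply Lemma~\ref{lem:cover} with $\eps=\frac1{h-1}$, and let $T=\frac{3n}{h-1}$. With probability $1-o(1)$ the following holds.
\begin{description}
\item[YES-case:] If $\tau(H)\le\frac{2n}{h-1}$, then $\unsat(\Phi_{1/2})\le T$.
\item[NO-case:] If $\tau(H)\ge\frac n2$, then $\unsat(\Phi_{1/2})\ge\frac n4>CT$.
\end{description}
Each variable belongs to at most two gadgets, so it occurs a bounded number of times. The constraints have distinct sets of variables by Lemma~\ref{lem:gadget}.

The statement about approximating $\unsat$ follows from Proposition~\ref{prop:bpp}. For the maximization problem take $C=2$. The number $m$ of constraints is $O(n)$, so $T\ge\gamma m$ for a constant $\gamma>0$. In the YES-case at least $m-T$ constraints can be satisfied, and in the NO-case fewer than $m-2T\le(1-\gamma)(m-T)$.
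\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{The gadgets}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now prove Lemma~\ref{lem:gadget}. Choose a smallest set of coordinates of $P$ on which some assignment has no satisfying extension, and let $t$ be its size. Since $P$ is nonconstant and 2-extendable, $3\le t\le k$. Let $R\subsetneq\bits^t$ be the projection of $P^{-1}(1)$ to these coordinates. By minimality,
\begin{equation}\label{eq:extend}
\text{every assignment to any $t-1$ coordinates extends to an element of $R$.}
\end{equation}
An $R$-constraint with random signs is simulated by a $P$-constraint in which the other $k-t$ coordinates hold fresh variables. We may therefore build the gadgets from $R$-constraints.

Call a vector $g\in\bits^{t-1}$ \emph{forcing} if exactly one of $(g,0)$ and $(g,1)$ lies in $R$. If $g$ is not forcing, then both lie in $R$, by~\eqref{eq:extend}. Let $B$ be the set of forcing vectors, and let $f=|B|/2^{t-1}$. Since $R\ne\bits^t$, we have $f>0$. There are two cases.
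\begin{itemize}
\item If $f=1$, then $R$ is a parity constraint. Indeed, suppose that two vectors that differ in one coordinate forced the same last bit. Their $t-2$ common coordinates, together with the opposite last bit, would contradict~\eqref{eq:extend}.
\item If $f<1$, then $B\oplus e_i\ne B$ for some unit vector $e_i$. Since $t-1\ge2$, we may reorder the first $t-1$ coordinates so that $B\oplus e_2\ne B$.
\end{itemize}
For example, for $k$-SAT we have $t=k$ and $|B|=1$.

\paragraph{Chains}
Each gadget has $t$ nonterminal variables $u_1,\dots,u_t$, which we call \emph{anchors}, and a further set $U$ of variables that includes the terminals. Let $(v_1,\dots,v_L)$ be a word over $U\cup\{u_2\}$, with $L\ge2$. A \emph{chain} on this word consists of the constraints
\[
R(y_{l-1},v_l,u_3,\dots,u_{t-1},y_l),\qquad l=1,\dots,L,
\]
each with its own random signs. Here $y_0=u_1$ and $y_L=u_t$, and $y_1,\dots,y_{L-1}$ are fresh variables used only in this chain. Our gadgets are unions of chains, which gives the last sentence of Lemma~\ref{lem:gadget}.

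Fix an assignment $\xi$ to $U$ and the anchors, and propagate it along the chain, starting from the value of $y_0$. Step $l$ \emph{succeeds} if the first $t-1$ arguments of constraint $l$, after its signs are applied, form a forcing vector. In that case exactly one value of $y_l$ satisfies the constraint, and we continue with this value. Otherwise we stop. The chain \emph{rejects} $\xi$ if all $L$ steps succeed and the value computed for $y_L$ differs from $\xi(u_t)$.

\begin{claim}\label{claim:chain}
Given $\xi$, the least number of violated constraints in a chain is $1$ if the chain rejects $\xi$, and is $0$ otherwise. The chain rejects $\xi$ with probability $f^L/2$.
\end{claim}

\begin{proof}
If all steps succeed, then the computed values are the only way to satisfy the first $L-1$ constraints. With these values, the last constraint is violated exactly when the chain rejects. Suppose instead that the propagation stops at step $l$. Keep the computed values of $y_1,\dots,y_{l-1}$. Using~\eqref{eq:extend}, choose $y_{L-1},\dots,y_l$ in this order so as to satisfy constraints $L,\dots,l+1$. Constraint $l$ holds for either value of $y_l$, so all constraints are satisfied.

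Whatever happened earlier, the signs of constraint $l$ make its first $t-1$ arguments uniform, so step $l$ succeeds with probability $f$. Its last sign then makes the computed value of $y_l$ uniform.
\end{proof}

It follows that $c(x)$ is the least number of rejecting chains, over all extensions $\xi$ of $x$ to $U$ and the anchors.

\paragraph{Parity constraints}
Suppose that $f=1$. Adding up the equations of a chain, we see that it accepts exactly when $v_1\oplus\dots\oplus v_L$ equals a fixed function of the anchors plus a uniformly random bit. These random bits are independent for different chains.

We use the parity checks of a Hamming code. Denote the blocks by $x^1,\dots,x^h$. Let $U$ consist of the terminals and one variable $w_S$ for each nonempty $S\subseteq[b]$. For each $S$ take a chain on the word $(u_2,w_S)$. For each $i\in[b]$ take a chain on the word that lists $x^1_i,\dots,x^h_i$ and all $w_S$ with $i\in S$.

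Fix the values $u$ of the anchors. The chains of the first kind prescribe a value for each $w_S$. With these values, the chains of the second kind all accept exactly when
\[
x^1\oplus\dots\oplus x^h=z(u),
\]
where $z(u)$ is uniformly distributed in $\bits^b$. If this equation fails on the nonempty set $S$ of coordinates, flip $w_S$. Then only the chain of $S$ rejects. So the excess is $0$, and every line contains a lucky point. By a union bound over $u$, a fixed point is lucky with probability at most $2^t2^{-b}$. This proves Lemma~\ref{lem:gadget} for $f=1$, with $\lambda=2^t$.

\paragraph{All other constraints}
Suppose that $f<1$. Form a word by writing the pair $(u_2,v)$ for each $v\in U$ in turn, and repeat this word $K$ times. The result has length $L=2K|U|$, and all our chains will be on this word. Put $\pi=f^L/2$ and $\theta=1-1/|B|<1$. The next claim shows that a long chain seldom rejects two assignments at once.

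\begin{claim}\label{claim:pair}
If $\xi\ne\xi'$ agree on the anchors, then a chain rejects both with probability at most $2\theta^K\pi$.
\end{claim}

\begin{proof}
Run the two propagations together. Suppose that both reach a given step, and that their first $t-1$ arguments at this step differ by the vector $d$. Then both succeed with probability $|B\cap(B\oplus d)|/2^{t-1}$. This equals $f$ if $d$ belongs to the group $\Gamma=\{d:B\oplus d=B\}$, and it is at most $\theta f$ otherwise. Recall that $e_2\notin\Gamma$.

Choose $v\in U$ with $\xi(v)\ne\xi'(v)$, and consider the two steps of one occurrence of the pair $(u_2,v)$. We show that, given any history in which both propagations reach this pair, both pass it with probability at most $\theta f^2$.
\begin{itemize}
\item If they enter with equal values of $y$, then they are identical in the first step. The difference in the second step is $e_2\notin\Gamma$.
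\item If they enter with different values and $e_1\notin\Gamma$, then the difference in the first step is $e_1\notin\Gamma$.
\item If they enter with different values and $e_1\in\Gamma$, then the difference in the second step is $e_2$ or $e_1\oplus e_2$. Neither lies in $\Gamma$.
\end{itemize}
The pair occurs $K$ times, so both propagations reach the end with probability at most $\theta^Kf^L=2\theta^K\pi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gadget} for $f<1$]
Let $\nu=\ln(2/\eta)$ and $\lambda=2^t\nu$. Let $U$ consist of the $hb$ terminals and $s$ hidden variables, and define $\mu$ by
\begin{equation}\label{eq:mu}
2^se^{-\mu}=\nu2^{-b}.
\end{equation}
As $s$ tends to infinity, so does $\mu$. We may thus fix $s$ so that $\mu>0$ and
\begin{equation}\label{eq:s}
2^{hb}(\mu+1)\exp\big(-\mu\nu2^{-b-1}\big)\le\eta/2 .
\end{equation}
The gadget consists of $M=\lceil\mu/\pi\rceil$ chains. We show that it has the required properties when $K$ is large enough. All limits below are for $K\to\infty$ with $h,b,s$ fixed. Since $f<1$, we have $\pi\to0$ and $M\pi\to\mu$.

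Let $Z(\xi)$ be the number of chains that reject $\xi$. It is binomial with parameters $M$ and $\pi$, so $\Pr[Z(\xi)=0]\le e^{-\mu}$. A point $x$ has $2^{s+t}$ extensions $\xi$, and so it is lucky with probability at most $2^{s+t}e^{-\mu}=\lambda2^{-b}$. This is (G3).

Let $\Omega$ be the set of assignments $\xi$ in which all anchors are zero. Its size does not depend on $K$. By Claim~\ref{claim:pair}, a chain rejects two or more members of $\Omega$ with probability $o(\pi)$. Hence for any numbers $z_\xi\in[0,1]$,
\[
\E\Big[\prod_{\xi\in\Omega}z_\xi^{Z(\xi)}\Big]
=\Big(1+\pi\sum_{\xi\in\Omega}(z_\xi-1)+o(\pi)\Big)^M
\longrightarrow\prod_{\xi\in\Omega}e^{\mu(z_\xi-1)} .
\]
That is, the variables $Z(\xi)$ for $\xi\in\Omega$ converge jointly to independent Poisson variables with mean $\mu$.

The points of a line have $2^{b+s}$ extensions in $\Omega$. By~\eqref{eq:mu}, the probability that none of them has $Z(\xi)=0$ tends to
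\[
(1-e^{-\mu})^{2^{b+s}}\le e^{-\nu}=\eta/2 .
\]
There are finitely many lines, so (G2) holds for large $K$.

It remains to bound the excess. If $c(x)\ge2$, then none of the $2^s$ extensions of $x$ in $\Omega$ has $Z(\xi)=1$. Therefore
\[
\limsup\,\Pr[c(x)\ge2]\le(1-\mu e^{-\mu})^{2^s}\le\exp\big(-\mu\nu2^{-b}\big).
\]
For any one extension $\xi$ of $x$ we have $c(x)\le Z(\xi)$ and $\E[Z(\xi)^2]\le(M\pi+1)^2$. By the Cauchy--Schwarz inequality,
\[
\E[\max(c(x)-1,0)]\le\E\big[Z(\xi)\cdot\mathbf 1_{c(x)\ge2}\big]\le(M\pi+1)\Pr[c(x)\ge2]^{1/2}.
\]
Summing over the $2^{hb}$ points $x$ and using~\eqref{eq:s}, we find that the upper limit of the expected excess is at most $\eta/2$. So (G1) also holds for large $K$.
\end{proof}

\begin{remark}
The hardness in Theorem~\ref{thm:uniform} holds for every other value of $p$ as well, under a randomized reduction. The reduction chooses the signs of $\Phi$ uniformly at random, and they remain uniform after the noise.
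\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Satisfiability and Biased Signs}\label{sec:biased}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The reduction of Section~\ref{sec:uniform} does not produce satisfiable formulas in the YES-case. We now show that a slight bias in the signs suffices to make satisfiability itself hard.

Write $p=(1-\delta)/2$ with $\delta\in(0,1]$. Under a fixed assignment, an occurrence of a true literal is false after the noise with probability $(1-\delta)/2$. An occurrence of a false literal is false after the noise with probability $(1+\delta)/2$. A sign that the reduction chooses uniformly at random stays uniform, and so a uniformly random 2-clause stays uniformly random.

Both reductions below first construct clauses of width three. To reach width $k$, we take $k-3$ new variables $z_1,\dots,z_{k-3}$ and add all of them to every clause, with independent uniformly random signs. We call these literals the \emph{padding}. Under a fixed assignment to $z$, the padding of each clause is false with probability $2^{-(k-3)}$, independently of everything else.

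\paragraph{Constant bias}
When $\delta$ is a constant, a single random 2-CNF formula can measure the value of a whole assignment.

\begin{theorem}\label{thm:gap}
Let $k\ge3$ and $p\in[0,1/2)$ be constants. There is $\gamma>0$ such that the following problem is $\NP$-hard under a $p$-robust reduction: given a $k$-CNF formula, distinguish the case that it is satisfiable from the case that every assignment violates at least a $\gamma$ fraction of its clauses.
\end{theorem}

\begin{proof}
Let $G$ be an instance of the problem in Theorem~\ref{thm:cut}, with $n$ vertices. The formula has a variable $x_v$ for each vertex and $N=Kn$ auxiliary variables, where $K$ is a constant chosen at the end. It consists of $M$ independent \emph{pairs} of clauses. To generate a pair, choose a uniformly random edge $uv$. Let $(\ell,\ell')$ be $(x_u,x_v)$ or $(\neg x_u,\neg x_v)$, each with probability $1/2$. Choose a uniformly random 2-clause $D$ on the auxiliary variables, and take a fresh variable $y$. The pair is
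\[
(\ell\vee\ell'\vee\pm y)\ \wedge\ (\pm y\vee D),
\]
where the two signs of $y$ are independent and uniform, and both clauses are padded.

Fix values for $x$ and $z$. Call a perturbed pair \emph{active} if $\ell$, $\ell'$ and both paddings are false, and the two signs of $y$ are opposite. A pair that is not active can be satisfied by choosing $y$, whatever the auxiliary variables are. An active pair can be satisfied if and only if its 2-clause is true. Given the set of active pairs, their 2-clauses are independent and uniform.

After the noise, $\ell$ and $\ell'$ are both false with probability $(1+\delta^2)/4$ if $x_u=x_v$, and with probability $(1-\delta^2)/4$ otherwise. So if $x$ cuts a fraction $q$ of the edges, each pair is independently active with probability
\[
\rho(q)=\frac{1+\delta^2(1-2q)}{8\cdot4^{k-3}} .
\]
This function is strictly decreasing. Set
\[
M=\Big\lceil\frac{2N}{\rho(s_0)+\rho(c_0)}\Big\rceil
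\qquad\text{and}\qquad
\beta=\frac{\rho(s_0)-\rho(c_0)}{\rho(s_0)+\rho(c_0)} .
\]
Then $M\rho(c_0)\le(1-\beta)N+1$ and $M\rho(s_0)\ge(1+\beta)N$. In the rest of the proof, the implied constants do not depend on $K$.

Suppose that some $x$ cuts at least a $c_0$ fraction of the edges, and fix it together with any $z$. With probability $1-e^{-\Omega(N)}$ at most $(1-\beta/2)N$ pairs are active. By Corollary~\ref{cor:2sat}, their 2-clauses can all be satisfied with probability $1-O(1/N)$. In this event $\Phi_p$ is satisfiable.

Suppose now that every cut has at most an $s_0$ fraction of the edges, and fix any $x$ and $z$. With probability $1-e^{-\Omega(N)}$ at least $(1+\beta/2)N$ pairs are active. Consider the 2-clauses of the first $\lceil(1+\beta/2)N\rceil\le2N$ active pairs, and let $\kappa\in(0,\beta/4]$. If an extension of $(x,z)$ violates at most $\kappa N$ clauses of $\Phi_p$, then these 2-clauses become satisfiable after some $\lfloor\kappa N\rfloor$ of them are removed. By Corollary~\ref{cor:2sat} and a union bound, this has probability at most
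\[
\binom{2N}{\lfloor\kappa N\rfloor}\cdot A\exp\big(-a(\beta/4)^3N\big),
\]
which is $e^{-\Omega(N)}$ if $\kappa$ is a small enough constant. Now choose $K$ so large that the union bound over the $2^{n+k-3}$ values of $(x,z)$ gives $o(1)$. Then with probability $1-o(1)$ every assignment violates more than $\kappa N$ of the $2M=O(N)$ clauses.
\end{proof}

\paragraph{Vanishing bias}
To tolerate a smaller bias we give each clause its own 2-CNF formula, whose density changes by an amount linear in $\delta$. The exponent $1/3$ below comes from the width of the window in Theorem~\ref{thm:window}.

\begin{theorem}\label{thm:bias}
Let $k\ge3$ and $\eps\in(0,1/3)$. Let $p=p(n)$ be a rational number, computable in time polynomial in $n$, such that $0\le p\le\frac12-n^{-1/3+\eps}$ for all large $n$. Then satisfiability of $k$-CNF formulas is $\NP$-hard under a $p$-robust reduction, where $n$ is the number of variables of the formula being perturbed.
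\end{theorem}

\begin{proof}
Let $\varphi$ be a 3-CNF formula with $m$ clauses and at most $3m$ variables, where $m$ is large. Set
\[
n=m^{\lceil1/\eps\rceil},\qquad \delta=1-2p(n),\qquad N=\Big\lfloor\frac n{2m}\Big\rfloor,\qquad M=\Big\lceil\frac{2^{k-2}N}{3+2\delta}\Big\rceil .
\]
Note that $\delta^3N\ge8n^{-1+3\eps}\cdot\frac n{4m}\ge m^2$.

For each clause $Q=(\ell_1\vee\ell_2\vee\ell_3)$ of $\varphi$ we construct a formula $\Phi^Q$ with $N$ auxiliary variables of its own. For each $i\in\{1,2,3\}$ it contains $M$ padded clauses of the form $(\ell_i\vee D)$. The $3M$ clauses $D$ are independent uniformly random 2-clauses on the auxiliary variables. Let $\Phi$ be the conjunction of the formulas $\Phi^Q$. It has at most $3m+k+mN\le n$ variables, and we add unused variables to make their number exactly $n$.

Fix $Q$, and fix values for its three variables and for $z$. Suppose that $j$ of the literals of $Q$ are true. Call a perturbed clause of $\Phi^Q$ \emph{active} if its first literal and its padding are false. What remains of $\Phi^Q_p$ is the conjunction of the 2-clauses of the active clauses. Given their number $Y$, these 2-clauses are independent and uniform. The variable $Y$ is a sum of independent indicators, and
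\[
\E Y=\frac{M}{2^{k-2}}\,\big(3+(3-2j)\delta\big).
\]
Since $3+2\delta\le5$, we get
\[
\E Y\ge(1+\delta/5)N\quad\text{if } j=0,
\qquad\qquad
\E Y\le(1-\delta/5)N+2\quad\text{if } j\ge1 .
\]
The variance of $Y$ is at most $\E Y=O(N)$. By Chebyshev's inequality, except with probability $O(1/(\delta^2N))$, we have $Y\ge(1+\delta/10)N$ in the first case and $Y\le(1-\delta/10)N$ in the second. Apply Corollary~\ref{cor:2sat} with $\beta=\delta/10$. Except with probability $O(1/(\delta^3N))=O(1/m^2)$, the fixed values extend to a satisfying assignment of $\Phi^Q_p$ if and only if they satisfy $Q$.

Take a union bound over the $m$ clauses and the $2^k$ choices of values for each of them. With probability $1-O(1/m)$, an assignment to the variables of $\varphi$ extends to a satisfying assignment of $\Phi_p$ if and only if it satisfies $\varphi$. In particular, $\Phi_p$ is then satisfiable if and only if $\varphi$ is.
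\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conclusion}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Max-3SAT stays $\NP$-hard to approximate when all of its signs are random, and 3-SAT stays $\NP$-hard when its signs retain a polynomially small bias. Two questions remain open.

The first concerns predicates that imply a clause of width two. A constraint in one of our chains needs two coordinates to connect to its neighbors and a third to read a variable, so the construction does not apply to them.

\begin{problem}
Are Max-2SAT and Max-2XOR hard to approximate when the graph is arbitrary and the signs are uniformly random, assuming only that $\NP\not\subseteq\BPP$?
\end{problem}

The second concerns smaller biases in Theorem~\ref{thm:bias}. When $1/4\le p\le1/2$, a formula with at least $4^kn$ clauses becomes unsatisfiable with high probability, by a union bound over the assignments. A formula with fewer clauses has $O(n)$ signs, and a bias of $o(n^{-1/2})$ changes their distribution by $o(1)$ in total variation. So improving the exponent $1/3$ beyond $1/2$ would answer the following question.

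\begin{problem}
Is satisfiability of 3-CNF formulas $\NP$-hard under a $1/2$-robust reduction?
\end{problem}

\begin{thebibliography}{99}

\bibitem{AGK21}
J.~Abascal, V.~Guruswami, and P.~K. Kothari.
Strongly refuting all semi-random Boolean CSPs.
In \emph{SODA}, 2021. arXiv:2009.08032.

\bibitem{Anderson70}
C.~W. Anderson.
Extreme value theory for a class of discrete distributions with applications to some stochastic processes.
\emph{Journal of Applied Probability}, 7, 1970.

\bibitem{AMX26}
P.~Anderson, P.~Manohar, and J.~Xu.
Certifiable near-optimality: A simple framework for unifying search and refutation for (semi)random CSPs.
arXiv:2609.38367, 2026.

\bibitem{ALMSS98}
S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy.
Proof verification and the hardness of approximation problems.
\emph{Journal of the ACM}, 45(3), 1998.

\bibitem{BBCKW01}
B.~Bollob\'as, C.~Borgs, J.~T. Chayes, J.~H. Kim, and D.~B. Wilson.
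The scaling window of the 2-SAT transition.
\emph{Random Structures \& Algorithms}, 18(3), 2001.

\bibitem{BBHR20}
S.~Boodaghians, J.~Brakensiek, S.~B. Hopkins, and A.~Rubinstein.
Smoothed complexity of 2-player Nash equilibria.
In \emph{FOCS}, 2020.

\bibitem{DGKR05}
I.~Dinur, V.~Guruswami, S.~Khot, and O.~Regev.
A new multilayered PCP and the hardness of hypergraph vertex cover.
\emph{SIAM Journal on Computing}, 34(5), 2005.

\bibitem{Feige02}
U.~Feige.
Relations between average case complexity and approximation complexity.
In \emph{STOC}, 2002.

\bibitem{Feige07}
U.~Feige.
Refuting smoothed 3CNF formulas.
In \emph{FOCS}, 2007.

\bibitem{FJ12}
U.~Feige and S.~Jozeph.
Universal factor graphs.
In \emph{ICALP}, 2012.

\bibitem{GGW10}
D.~Gamarnik, D.~A. Goldberg, and T.~Weber.
PTAS for maximum weight independent set problem with random weights in bounded degree graphs.
In \emph{SODA}, 2010.

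\bibitem{GKM22}
V.~Guruswami, P.~K. Kothari, and P.~Manohar.
Algorithms and certificates for Boolean CSP refutation: smoothed is no harder than random.
In \emph{STOC}, 2022. arXiv:2109.04415.

\bibitem{GL17}
V.~Guruswami and E.~Lee.
Inapproximability of $H$-transversal/packing.
\emph{SIAM Journal on Discrete Mathematics}, 31(3), 2017.

\bibitem{GMR05}
V.~Guruswami, D.~Micciancio, and O.~Regev.
The complexity of the covering radius problem.
\emph{Computational Complexity}, 14(2), 2005.

\bibitem{Hastad01}
J.~H{\aa}stad.
Some optimal inapproximability results.
\emph{Journal of the ACM}, 48(4), 2001.

\bibitem{KMOW17}
P.~K. Kothari, R.~Mori, R.~O'Donnell, and D.~Witmer.
Sum of squares lower bounds for refuting any CSP.
In \emph{STOC}, 2017.

\bibitem{McD89}
C.~McDiarmid.
On the method of bounded differences.
In \emph{Surveys in Combinatorics}, Cambridge University Press, 1989.

\bibitem{RS15}
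D.~Reichman and I.~Shinkar.
On percolation and $\NP$-hardness.
arXiv preprint, 2015.

\bibitem{ST04}
D.~A. Spielman and S.-H. Teng.
Smoothed analysis of algorithms: Why the simplex algorithm usually takes polynomial time.
\emph{Journal of the ACM}, 51(3), 2004.

\end{thebibliography}

\end{document}
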